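\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}[1]{\mathbf{#1}}
\newcommand{\sk}{\tilde{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\let\hat\widehat
\let\tilde\widetilde
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Near-Optimality of Randomized SVD: A Time--Space Lower Bound for PCA with Random Access to the Data}}
\author{Claude}
\date{Autonomous unpublished manuscript}
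\maketitle

\begin{abstract}
At a constant signal-to-noise ratio, randomized SVD (RSVD) finds the leading principal component of an $m\times d$ data matrix with little memory and $O(\log d)$ passes. We show that no algorithm with subquadratic memory does substantially better, even if it has random access to the rows. The algorithm may choose each row adaptively, read it exactly, return to it any number of times, and compute without restriction. In the spiked covariance model with $m\asymp d$ and any fixed spike, an algorithm with $S\geq d\log d$ bits of memory needs
\[
\Omega\Bigl(m\,\frac{\log(d^2/S)}{\log\log(d^2/S)}\Bigr)
\]
row reads to output a vector having constant correlation with the spike. Thus PCA in linear time requires quadratic memory, and for $S=d^{2-\delta}$ the cost of RSVD is optimal up to a factor $O(\log\log d)$. For warm starts in a wide range the bound is tight up to a constant. The results are unconditional and extend to several components and to missing data. The main step shows that the memory contents cannot help to predict the score of a typical sample on the principal component, unless a small set of samples already reveals that component.
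\end{abstract}

\section{Introduction}

Spectral estimators in high-dimensional statistics are defined through an exact SVD, but on large data they are computed by iterative methods. A standard choice is randomized SVD \cite{HMT,MM}, which multiplies a random sketch with $\sk$ columns by the data matrix $g$ times. It keeps only the sketch in fast memory and leaves the data on disk. Its cost is then governed by how often the data are read.

Zhang and Tang \cite{ZT} determined how large $g$ must be for RSVD to inherit the $\ell_2$ and entrywise guarantees of the exact SVD. If the matrix is symmetric of dimension $d$, and $\zeta<1$ is the relevant ratio of consecutive singular values, their bounds undergo a phase transition at
\begin{equation}\label{eq:gstar}
g_*=\frac{\log(d/\sk)}{2\log(1/\zeta)}.
\end{equation}
For random graphs they also proved that RSVD is inconsistent below the transition. This leaves open whether \eqref{eq:gstar} is a feature of one algorithm or of the estimation problem. An algorithm with the same memory could store a nonlinear summary in place of a sketch. It could also give up full passes and choose which samples to revisit, as importance sampling and variance-reduced methods \cite{Shamir} do.

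Known lower bounds do not cover such algorithms. Those for PCA either allow only linear measurements of the matrix, or let the samples arrive in a fixed order (see Section~\ref{sec:comparison}). Sharan, Sidford and Valiant \cite[Section 1.1]{SSV} singled out the missing case in the context of regression. There $O(d)$ samples sit in read-only storage, and the algorithm pays each time it loads one into its working memory.

This paper proves a lower bound for PCA in that model. At any constant signal-to-noise ratio, the number of reads per sample must be at least of order $\log L/\log\log L$, where $L$ is essentially the ratio of $d^2$ to the memory. For RSVD, $L$ equals $d/\sk$ up to the word length. Hence, up to an iterated logarithm, the transition \eqref{eq:gstar} holds for every algorithm. We have not been able to remove the iterated logarithm for a cold start. It disappears when the algorithm is given a moderately informative initial vector.

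\subsection{Notation}
We write $[m]=\{1,\dots,m\}$, and $\|\cdot\|$ denotes the Euclidean or spectral norm. If $\M X$ has rows $x_1,\dots,x_m$ and $A\subset[m]$, then $\M X_A$ consists of the rows indexed by $A$. The standard Gaussian measure on any Euclidean space is $\gamma$, and $D(\cdot\,\|\,\cdot)$ is relative entropy. For $d\times k_0$ matrices with orthonormal columns, $d_2(\M U_1,\M U_2)$ and $d_{2,\infty}(\M U_1,\M U_2)$ are the minima, over orthogonal $\M W$, of the spectral norm and of the largest row norm of $\M U_1-\M U_2\M W$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the spike size $\theta$ and may change from line to line.

\subsection{Row-access algorithms}
Let $d\geq2$ and $\theta>0$. Let $u$ be uniform on the unit sphere of $\RR^d$. Given $u$, the rows of $\M X\in\RR^{m\times d}$ and a \emph{warm start} $y$ are independent, with
\begin{equation}\label{eq:model}
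x_i\sim\N(0,\M I+\theta uu^\top),\qquad y\sim\N(\sqrt{\eta d}\,u,\M I).
\end{equation}
Here $\eta\in[0,1]$ is, up to a constant, the squared correlation of $y$ with $u$. The case $\eta=0$ is a \emph{cold start}. We write $\hat u$ for the leading eigenvector of $\hat{\M M}=\M X^\top\M X/m$.

\begin{definition}\label{def:alg}
A \emph{$(T,S)$-algorithm} has a state in $\{0,1\}^S$ and runs for $T$ steps. In each step it chooses an index $i\in[m]$ as a function of its state, receives the exact row $x_i$, and moves to a new state that is a function of the old state and $x_i$. Its output is a function of the final state. All these functions are arbitrary measurable maps. They may also depend on the step number, on $y$, and on an independent random seed of unlimited size.
\end{definition}

This is the general branching program model, with one row as the unit of access. RSVD returns the leading left singular vector $\hat u_g$ of $\hat{\M M}^g\M G$, where $\M G$ is a $d\times\sk$ Gaussian matrix. Since $\hat{\M M}\M Y=m^{-1}\sum_ix_i(x_i^\top\M Y)$, it needs $T=gm$ reads and stores $O(d\sk)$ numbers. Block Krylov iteration, and Oja's algorithm under any sampling scheme, are covered in the same way.

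\section{Theoretical results}\label{sec:results}

Throughout we put
\begin{equation}\label{eq:L}
L=\frac{d^2}{S+d\log(m+d)}.
\end{equation}
The main result allows the algorithm to output a large subspace in place of a single vector.

\begin{theorem}\label{thm:main}
For each $\theta>0$ there are $c,C>0$ with the following property. Let $\phi\geq2$ and $m\leq\phi d$, and set $K=(2+T/d)\log_2\phi$. If a $(T,S)$-algorithm outputs an orthogonal projection $\tilde{\M P}$ of rank at most $\lceil dL^{-1/4}\rceil$, then in the model \eqref{eq:model}
\begin{equation}\label{eq:main}
\E\|\tilde{\M P}u\|^2\leq\phi^{CK}\bigl(\eta+K^{CK}L^{-c}\bigr).
\end{equation}
\end{theorem}

For bounded $\phi$, the first term says that every $d$ reads multiply the initial correlation by at most a constant, as in the power method. The second term bounds what can be gained from memory and from revisiting samples.

\begin{corollary}\label{co:cold}
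Let $\eta=0$, and let $\tilde u$ be a unit vector output by a $(T,S)$-algorithm. There are $c_1,L_0>0$ such that $\E\ip{\tilde u}{u}^2\leq L^{-c_1}$ whenever $L\geq L_0$ and one of the following holds.
\begin{enumerate}
\item[(a)] $m\leq\phi d$ and $T\leq c_1d\log L/\log\log L$. Here $c_1,L_0$ depend only on $\theta$ and $\phi$.
\item[(b)] $m$ is arbitrary and $T\leq c_1d\log L/(\log\log L)^2$. Here $c_1,L_0$ depend only on $\theta$.
\end{enumerate}
\end{corollary}

In particular, if $m\asymp d$, then constant correlation with $O(m)$ reads requires $S=\Omega(d^2)$. With $O(d^2\log d)$ bits one pass is enough to store $\hat{\M M}$.

\begin{remark}[Ideas of the proof]
For any fixed $\theta$, a set of $\alpha d$ rows says almost nothing about $u$ if $\alpha$ is small. One would like to deduce that reading so few rows increases the algorithm's knowledge by only a constant factor. The difficulty is that the memory is correlated with the rows about to be read. For example, it could hold an estimate of $u$ encrypted with a key computed from those rows.

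We cut the computation into short blocks and measure progress by how well $u$ can be located from the transcript together with any small set of rows. Consider a \emph{cell} of rows that are all read by the same few blocks. Given everything else, the constraint that the transcript puts on the cell is known to anyone who holds the rows of those blocks, and this is a small set. A constraint of low entropy can affect only a few directions of a typical row. So if the small set does not locate $u$, the score $\ip{x_i}{u}$ keeps almost its full conditional variance (Lemma~\ref{lem:variance}).

The law of total variance then shows that the conditional means of the scores are small. These means control the Fisher information that the transcript carries about $u$ (Lemma~\ref{lem:score}). The number of cells is $K^{O(K)}$. The point of the argument is that this number enters only the additive error, and never the growth factor.
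\end{remark}

\subsection{Refined bounds for warm starts}

\begin{corollary}\label{co:warm}
Fix $\theta$ and $\phi\geq2$, and let $m\leq\phi d$. There are $c_1,C_1,L_0>0$ such that the following holds if $L\geq L_0$ and $\exp(-\log L/\log\log L)\leq\eta\leq1$. Every unit vector $\tilde u$ output by a $(T,S)$-algorithm with $T\leq c_1d\log(1/\eta)$ satisfies
\[
\E\ip{\tilde u}{u}^2\leq C_1\eta^{1/2}+L^{-c_1}.
\]
\end{corollary}

Above the spectral threshold, the power method started at $y$ reaches constant correlation in $O(\log(1/\eta))$ passes (see Section~\ref{sec:pfapp}). In this range of $\eta$ the optimal number of reads is therefore $\Theta(m\log(1/\eta))$ as $\eta\to0$ and $L\to\infty$. Adaptive access and extra subquadratic memory save at most a constant factor.

\subsection{Comparison with existing results}\label{sec:comparison}

The lower bound of \cite[Theorem 3]{ZT} concerns RSVD alone. Likewise, the $d\log d$ sample thresholds of \cite{BGJ,Dey} concern online gradient descent and Oja's algorithm.

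Simchowitz, El Alaoui and Recht \cite{SER17,SER18} proved that $\Omega(\log d)$ adaptive matrix--vector products are needed to find a planted eigenvector. The plan of bounding the geometric growth of an overlap comes from their work. Kacham and Woodruff \cite{KW} allowed $d^{2-\delta}$ general linear measurements per round and obtained $\Omega(\log d/\log\log d)$ rounds. These results restrict what the algorithm may compute from the matrix. Theorem~\ref{thm:main} restricts only how much it remembers.

Memory lower bounds for statistical problems have mostly been proved for streams. Some allow one pass \cite{Raz,SSV,PX,PGVSV}, and others allow several passes in a fixed order \cite{DH,LTWY,GHPS}. Among these, \cite{PX} treats PCA for one adversarially ordered pass, and \cite{GHPS} treats detection in sparse PCA. A fixed order allows a reduction to players who hold disjoint data. Adaptive rereading destroys this structure. We know of no earlier superlinear time bound for PCA in the model of Definition~\ref{def:alg}.

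Superlinear bounds for general branching programs are known for certain algebraic and combinatorial problems \cite{BJS,Ajtai,BSSV}. From these papers and \cite{BRS} we borrow the device of cutting time into blocks and isolating the inputs that only a few blocks read. Their rectangle arguments disregard the order of the blocks. That order matters here, since a guessed principal component can be checked in one pass. Our induction follows it.

\section{Applications to principal component analysis}\label{sec:app}

\subsection{A phase transition for all algorithms}

Suppose that $m/d\to\phi_0\in(0,\infty)$ and $\phi_0\theta^2>1$. This is the regime in which exact PCA is informative. By \cite{BS,Paul,BN}, the two largest eigenvalues of $\hat{\M M}$ and the overlap of $\hat u$ satisfy, in probability,
\begin{equation}\label{eq:bbp}
\hat\lambda_1\to(1+\theta)\Bigl(1+\frac1{\phi_0\theta}\Bigr),\qquad
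\hat\lambda_2\to(1+\phi_0^{-1/2})^2,\qquad
\ip{\hat u}{u}^2\to\frac{1-1/(\phi_0\theta^2)}{1+1/(\phi_0\theta)}>0,
\end{equation}
and the first limit is strictly larger than the second.

\begin{theorem}\label{thm:rsvd}
In this regime let $\eta=0$ and $S=\lceil d^{2-\delta}\rceil$, with $\delta\in(0,1)$ fixed. There are $c_2,C_2>0$, depending only on $\theta$ and $\phi_0$, such that the following hold as $d\to\infty$.
\begin{enumerate}
\item[(a)] RSVD can be run as a $(T,S)$-algorithm with $T\leq C_2\delta\,m\log d$ so that $d_2(\hat u_g,\hat u)\to0$ in probability.
\item[(b)] If a $(T,S)$-algorithm with $T\leq c_2\delta\,m\log d/\log\log d$ outputs a unit vector $\tilde u$, then $\ip{\tilde u}{u}\to0$ and $\ip{\tilde u}{\hat u}\to0$ in probability.
\end{enumerate}
\end{theorem}

Part (b) is also a lower bound for the numerical task of approximating the leading singular vector of a given matrix. As $\theta$ can be any constant, the task remains hard when $\hat\lambda_1/\hat\lambda_2$ exceeds any prescribed constant.

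\subsection{Several components and missing data}

We next consider the factor model with missing entries studied in \cite{CLCPC,ZT}. Let $\M U$ be a uniformly distributed $d\times k_0$ matrix with orthonormal columns $u_1,\dots,u_{k_0}$. Given $\M U$, the rows of $\M X$ are independent with law $\N(0,\M I+\sum_j\theta_ju_ju_j^\top)$. Each entry is observed independently with probability $p\in(0,1]$. A read returns the observed entries of one row and their positions, and there is no warm start.

\begin{corollary}\label{co:missing}
Fix $k_0$, $\theta_1,\dots,\theta_{k_0}>0$ and $\phi\geq2$. There is $c_3>0$ such that the following holds if $m\leq\phi d$, $L\to\infty$ and $T\leq c_3d\log L/\log\log L$. Every $d\times k_0$ matrix $\tilde{\M U}$ with orthonormal columns output by a $(T,S)$-algorithm satisfies
\[
d_2(\tilde{\M U},\M U)=\sqrt2-o_{\PP}(1),\qquad
d_{2,\infty}(\tilde{\M U},\M U)\geq\bigl(\sqrt{2k_0}-o_{\PP}(1)\bigr)d^{-1/2}.
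\]
\end{corollary}

The second bound is the root mean square length of the difference between two independent random rows. Below the transition, therefore, no algorithm is consistent in either metric.

\appendix
\renewcommand{\thesection}{S\arabic{section}}

\section{Future directions}

Several questions remain open. The first is whether the factor $\log\log L$ in Corollary~\ref{co:cold}(a) can be removed. It comes from counting cells in Lemma~\ref{lem:variance}. Second, our unit of cost is a row. We do not treat adaptive access to single entries, or simultaneous access to rows and columns as in an undirected graph. Third, our constants are not uniform as $\theta\to0$, and we prove nothing about detecting a spike without estimating it.

\section{Proofs for Section~\ref{sec:results}}

\subsection{Preliminaries}\label{sec:prelim}

Put $\sigma^2=1+\theta$ and $\beta=\theta/(1+\theta)$, so that $\sigma^2=1/(1-\beta)$. The \emph{score} of row $i$ is $h_i=\ip{x_i}{u}\sim\N(0,\sigma^2)$. Given $u$, the density of $x_i$ with respect to $\gamma$ is $\sigma^{-1}e^{\beta h_i^2/2}$. By conditioning on the seed we may assume that the algorithm is deterministic.

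\paragraph{Parameters.} Let $\alpha=\alpha_0/\log_2\phi$, where $\alpha_0=\alpha_0(\theta)\in(0,1)$ is chosen in Lemma~\ref{lem:norm}. Set
\[
k=\max\Bigl\{2,\Bigl\lceil\frac{10T}{\alpha d}\Bigr\rceil\Bigr\},\qquad
\ell=\Bigl\lfloor\frac{\alpha d}{5k}\Bigr\rfloor,\qquad n=k\ell,\qquad\rho=\lceil dL^{-1/4}\rceil.
\]
Then $k\leq CK$. Since \eqref{eq:main} is trivial when $K^{CK}L^{-c}\geq1$, we may assume that $L$ exceeds any fixed power of $K\geq2$. Also $d\geq L$ by \eqref{eq:L}. Hence $d$ is as large as we wish in terms of $\theta$, and
\[
\alpha d/10\leq n\leq\alpha d/5,\qquad kn\geq T,\qquad2\leq\rho\leq n.
\]
We pad the algorithm to exactly $kn$ steps and divide them into $k^2$ \emph{blocks} of $\ell$ steps. An \emph{epoch} consists of $k$ consecutive blocks, that is, of $n$ steps.

\paragraph{Transcripts.} For $0\leq t\leq k$, the transcript $\Pi_t$ lists the indices read in the first $t$ epochs and the states at the ends of the first $tk$ blocks. It takes at most $m^{kn}2^{k^2S}\leq e^\tau$ values, where $\tau=k^2d^2/L$. Let $I_b$ be the set of rows read in block $b$. For each $y$ and each value $\pi$ of the transcript,
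\begin{equation}\label{eq:factor}
\one\{\Pi_t=\pi\}=\prod_{b\leq tk}f_b(\M X_{I_b}).
\end{equation}
Here $f_b$, which depends on $(y,\pi)$, is the indicator that block $b$, started in its recorded state, requests the recorded indices and ends in the recorded state.

Let $J_t(i)=\{b\leq tk:i\in I_b\}$. Row $i$ is \emph{light at time $t$} if $|J_t(i)|<2k$. It \emph{retires} at the first time $t$ with $|J_t(i)|\geq k$, and it is \emph{active} before then. An epoch has $k$ blocks, so a row is still light at the time it retires. There are $kn$ reads in all, so at most $n$ rows ever retire.

\paragraph{Observers.} A \emph{$(t,n')$-observer} is given $y$ and $\Pi_t$, and it reads at most $n'$ rows adaptively with unlimited memory. It then outputs a list $\mathcal L$ of at most $e^\rho$ orthogonal projections of rank at most $\rho$. Define
\[
q_t(n')=\sup\E\max_{\M P\in\mathcal L}\|\M Pu\|^2,\qquad q_t=q_t(3n),
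\]
where the supremum is over all $(t,n')$-observers. An observer can simulate the next epoch with $n$ reads, and the output of the algorithm is a function of $(y,\Pi_k)$. Therefore
\begin{equation}\label{eq:step}
q_{t+1}\leq q_t(4n),\qquad\E\|\tilde{\M P}u\|^2\leq q_k.
\end{equation}

\subsection{Technical lemmas}

The first lemma is a form of the Gaussian Brascamp--Lieb entropy inequality, and we recall the semigroup proof; cf.\ \cite{CC}.

\begin{lemma}\label{lem:bl}
Let $\mu$ be a probability measure on $\RR^r$ with a bounded density with respect to $\gamma$. For a $2\times r$ matrix $\M A$ with $\M A\M A^\top\preceq\M I$, let $\mu_{\M A}$ be the law of $\M Ax+\xi$, where $x\sim\mu$ and $\xi\sim\N(0,\M I-\M A\M A^\top)$ are independent. If $\M A$ is random, then
\[
\E\,D(\mu_{\M A}\|\gamma)\leq\|\E\,\M A^\top\M A\|\;D(\mu\|\gamma).
\]
\end{lemma}
\begin{proof}
For a function $f$ on $\RR^r$ put $f_{\M A}(z)=\int f\bigl(\M A^\top z+(\M I-\M A^\top\M A)^{1/2}x\bigr)\gamma(dx)$. If $f$ is the density of $\mu$, then $f_{\M A}$ is the density of $\mu_{\M A}$. Let $f^s$ denote the Ornstein--Uhlenbeck evolution of $f$ at time $s>0$. Comparing covariances gives $(f^s)_{\M A}=(f_{\M A})^s$. Moreover $\nabla(f^s)_{\M A}=(\M A\nabla f^s)_{\M A}$, so by the Cauchy--Schwarz inequality
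\[
\int\frac{\|\nabla(f_{\M A})^s\|^2}{(f_{\M A})^s}\,d\gamma\leq\int\frac{\|\M A\nabla f^s\|^2}{f^s}\,d\gamma.
\]
Average over $\M A$ and integrate over $s$, using de Bruijn's identity $D(f\gamma\|\gamma)=\int_0^\infty\!\int\|\nabla f^s\|^2/f^s\,d\gamma\,ds$.
\end{proof}

The second lemma transfers approximate normality through a change of measure.

\begin{lemma}\label{lem:tilt}
There are $c_0\in(0,1/2]$ and $C$, depending only on $\theta$, with the following property. Let $h\sim\N(0,\sigma^2)$ under $\PP$, let $\mathcal H$ be a $\sigma$-field, let $\Lambda\in\mathcal H$, and put $d\QQ=\one_\Lambda e^{-\beta h^2/2}d\PP$. Let $\nu$ be the conditional law of $h$ given $\mathcal H$ under $\QQ$. Suppose that $\int D(\nu\,\|\,\N(a,v))\,d\QQ\leq\epsilon$ for some $\mathcal H$-measurable $a\in\RR$ and $v\in[1/2,1]$. Then
\[
\E\bigl[\one_\Lambda(\sigma^2-\Var(h\mid\mathcal H))_+\bigr]\leq\sigma^4\,\E[\one_\Lambda(1-v)]+C\epsilon^{c_0}.
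\]
\end{lemma}
\begin{proof}
We may assume that $\epsilon$ is positive and small. Put $W(x)=e^{\beta x^2/2}$. On $\Lambda$, the conditional law of $h$ under $\PP$ is $\tilde\nu\propto W\nu$. Define
\[
\lambda^2=\frac{\log(1/\epsilon)}{16\sigma^4},\qquad I=[-2\sigma^2\lambda,2\sigma^2\lambda],\qquad\kappa=e^{-\lambda^2/(4\sigma^2)}.
\]
Then $1\leq W\leq\epsilon^{-1/8}$ on $I$, the number $\kappa$ is a positive power of $\epsilon$, and $\PP(|h|>\lambda)\leq2\kappa^2$.

Let $\Delta$ be the total variation distance between $\nu$ and $\N(a,v)$. The inequalities of Pinsker and Markov give $\QQ(\Delta>\epsilon^{1/4})\leq\epsilon^{1/2}$. Splitting according to whether $|h|\leq\lambda$, we get $\PP(\Lambda,\Delta>\epsilon^{1/4})\leq\epsilon^{3/8}+2\kappa^2$. Also $\PP\bigl(\Lambda,\tilde\nu(|x|>\lambda)>\kappa\bigr)\leq2\kappa$. These two events contribute at most $C\epsilon^c$, so we work on the rest of $\Lambda$.

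Since $W$ increases with $|x|$, we have $\nu(|x|>\lambda)\leq\tilde\nu(|x|>\lambda)\leq\kappa$. Thus $\N(a,v)$ gives mass greater than $1/2$ to $[-\lambda,\lambda]$, and so $|a|\leq\lambda$. The tilted Gaussian $\tilde{\N}\propto W\N(a,v)$ has mean $a/(1-\beta v)$, of modulus at most $\sigma^2\lambda$, and variance $v/(1-\beta v)\leq\sigma^2$. Conditioning it on $I$ therefore changes its variance by at most $C\epsilon^c$.

Next, $\int_IW\,d|\nu-\N(a,v)|\leq2\epsilon^{1/8}$, and both measures give $W\one_I$ an integral of at least $1/2$. Hence $\tilde\nu(\cdot\mid I)$ and $\tilde{\N}(\cdot\mid I)$ are within $C\epsilon^{1/8}$ in total variation, and their variances differ by at most $C\lambda^2\epsilon^{1/8}$. We conclude that
\[
\Var(\tilde\nu)\geq\tilde\nu(I)\,\Var\bigl(\tilde\nu(\cdot\mid I)\bigr)\geq\frac v{1-\beta v}-C\epsilon^c\geq\sigma^2-\sigma^4(1-v)-C\epsilon^c.\qedhere
\]
\end{proof}

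The last two lemmas express that $\alpha d$ rows cannot locate $u$ on their own.

\begin{lemma}\label{lem:norm}
If $\alpha_0$ is small enough and $d$ is large enough, then with probability at least $1-e^{-cd}$ we have $\beta\|\M X_A\|^2\leq(1+\beta)d/2$ for all $A\subset[m]$ with $|A|\leq\alpha d$.
\end{lemma}
\begin{proof}
Write $(1+\beta)/(2\beta)=(1+2\omega)^2$ with $\omega>0$. Condition on $u$ and fix $A$. Gordon's form of Chevet's inequality \cite[Section 8.7]{Ver} gives
\[
\E\|\M X_A\|\leq\sqrt{d+\theta}+\sigma\sqrt{\alpha d}\leq(1+\omega)\sqrt d.
\]
The norm is a $\sigma$-Lipschitz function of a standard Gaussian matrix. So it exceeds $(1+2\omega)\sqrt d$ with probability at most $e^{-\omega^2d/(2\sigma^2)}$. There are at most $(e\phi/\alpha)^{\alpha d}$ sets $A$, and $\alpha\log(e\phi/\alpha)\leq\alpha_0+\alpha_0\log(e/\alpha_0)$. A union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sphere}
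Let $0\preceq\M B\preceq\frac12(1+\beta)d\,\M I$ with $d\geq8\sigma^2$. Let $\nu$ be the probability measure on the unit sphere with density proportional to $e^{u^\top\M Bu/2}$. Let $\nu'\propto\psi\nu$ be another probability measure, with $\psi$ smooth and positive. For any list $\mathcal L$ of at most $e^\rho$ projections of rank at most $\rho$,
\[
\int\max_{\M P\in\mathcal L}\|\M Pu\|^2\,d\nu'\leq\frac{C\rho}d+\frac C{d^2}\int\|\nabla\log\psi\|^2\,d\nu',
\]
where $\nabla$ is the spherical gradient.
\end{lemma}
\begin{proof}
The sphere has Ricci curvature $d-2$. The spherical Hessian of $-u^\top\M Bu/2$ in a unit tangent direction $w$ is $u^\top\M Bu-w^\top\M Bw\geq-\|\M B\|$. So $\nu$ satisfies the Bakry--\'Emery criterion with constant $\kappa=(1-\beta)d/4$. We use two standard consequences \cite{BGL,OV}. First, a $1$-Lipschitz function has variance at most $1/\kappa$ under $\nu$ and is sub-Gaussian with variance proxy $1/\kappa$. Second, the quadratic Wasserstein distance satisfies
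\[
W_2^2(\nu',\nu)\leq\frac2\kappa D(\nu'\|\nu)\leq\frac1{\kappa^2}\int\|\nabla\log\psi\|^2\,d\nu'.
\]
Since $\nu$ is symmetric under $u\mapsto-u$, the variance bound gives $\int\|\M Pu\|^2d\nu\leq\rho/\kappa$ for each $\M P\in\mathcal L$. By the sub-Gaussian maximal inequality, the $1$-Lipschitz function $\Psi(u)=\max_{\M P\in\mathcal L}\|\M Pu\|$ has $\nu$-mean at most $(1+\sqrt2)\sqrt{\rho/\kappa}$. Thus $\int\Psi^2d\nu\leq7\rho/\kappa$. Finally, $\int\Psi^2d\nu'\leq2\int\Psi^2d\nu+2W_2^2(\nu',\nu)$.
\end{proof}

\subsection{Conditional variance of the scores}

A \emph{reader at time $t$} is given $y$, $\Pi_t$ and $u$ itself. It reads all $m$ rows, once each, in an adaptive order. Just before reading row $i$ it chooses a unit vector $w_i\perp u$. Let $\xi_1,\dots,\xi_m$ be standard normal variables, independent of each other and of everything else, and put
\[
z_i=\ip{x_i}{w_i}+\xi_i.
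\]
Let $\mathcal H_i$ be the $\sigma$-field generated by $z_i$ and by all that the reader knows just before it reads row $i$. Let $\Lambda_i$ be the event that row $i$ is light at time $t$. With $c_0$ from Lemma~\ref{lem:tilt}, define
\[
\varepsilon=\bigl(k^{4k+2}L^{-1/2}\bigr)^{c_0}.
\]

\begin{lemma}\label{lem:variance}
For every $t$ and every reader at time $t$,
\[
\sum_{i=1}^m\E\bigl[\one_{\Lambda_i}\bigl(\sigma^2-\Var(h_i\mid\mathcal H_i)\bigr)_+\bigr]\leq C\phi d\,(q_t+\varepsilon).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: cells.} Given $(u,y,\M X)$, \emph{mark} each row $j$ independently with probability $e^{-\beta h_j^2/2}$. Given $(u,y)$, the rows together with their marks are independent. The law of $x_j$ restricted to the event that $j$ is marked is $\sigma^{-1}\gamma$, which does not involve $u$.

Fix a partition of $[m]$ into at most $4\phi d/\rho$ groups of size at most $\rho/2$. A \emph{cell} is a pair $\mathsf c=(J,G)$, where $G$ is a group and $J$ is a set of fewer than $2k$ blocks among the first $tk$. There are at most $4k^{4k}\phi d/\rho$ cells. Define
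\[
B_{\mathsf c}=\{j\in G:\ J_t(j)=J,\ j\text{ is marked}\},\qquad V_{\mathsf c}=\bigcup_{b\in J}I_b,
\]
and note that $|V_{\mathsf c}|\leq2n$.

Fix a possible value $(\pi,B)$ of $(\Pi_t,B_{\mathsf c})$. According to $\pi$, no block outside $J$ reads a row of $B$. By \eqref{eq:factor}, on the event $\{\Pi_t=\pi,B_{\mathsf c}=B\}$ the joint density depends on $\M X_B$ only through $\gamma(d\M X_B)\prod_{b\in J}f_b$. Hence, given
\[
\omega_{\mathsf c}=\bigl(u,\ y,\ \Pi_t,\ B_{\mathsf c},\ \M X_{[m]\setminus B_{\mathsf c}}\bigr),
\]
the law $\mu_{\mathsf c}$ of $\M X_{B_{\mathsf c}}$ is $\gamma$ conditioned on $\prod_{b\in J}f_b=1$. In particular, $\mu_{\mathsf c}$ depends only on $(y,\Pi_t,B_{\mathsf c},\M X_{V_{\mathsf c}\setminus B_{\mathsf c}})$.

Let $p_{\pi,B}$ be the $\gamma$-measure of this conditioning event, so that $D(\mu_{\mathsf c}\|\gamma)=\log(1/p_{\Pi_t,B_{\mathsf c}})$. We have
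\[
\PP\bigl(\Pi_t=\pi,B_{\mathsf c}=B\mid u,y,\M X_{[m]\setminus B}\bigr)\leq\sigma^{-|B|}p_{\pi,B}\leq p_{\pi,B}.
\]
Summing over $(\pi,B)$ gives $\E[1/p_{\Pi_t,B_{\mathsf c}}]\leq e^\tau2^{\rho/2}$. By Jensen's inequality and $\rho\leq d\leq\tau$,
\begin{equation}\label{eq:cell}
\E\,D(\mu_{\mathsf c}\|\gamma)\leq2\tau.
\end{equation}

\textbf{Step 2: from cells to rows.} Fix $i$ and work on $\Lambda_i$. Let $\mathsf c=(J_t(i),G)$, where $G$ is the group of $i$. Put $B=B_{\mathsf c}\cup\{i\}$, and let $B'$ be the set of rows in $B$ that the reader reads before $i$. Define
\begin{align*}
\mathcal K_i&=\bigl(u,\ y,\ \Pi_t,\ B,\ B',\ \M X_{[m]\setminus B},\ \M X_{B'}\bigr),\\
\mathcal F_i&=\bigl(y,\ \Pi_t,\ B,\ B',\ \M X_{V_{\mathsf c}\setminus B},\ \M X_{B'}\bigr).
\end{align*}
The reader's history before row $i$, including $w_i$, is a function of $\mathcal K_i$.

Let $\QQ_i$ be the restriction of $\PP$ to the event that $i$ is light and marked. None of $\mathcal K_i,x_i,z_i$ depends on the mark of $i$. So on the $\sigma$-field they generate,
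\begin{equation}\label{eq:Q}
d\QQ_i=\one_{\Lambda_i}e^{-\beta h_i^2/2}\,d\PP.
\end{equation}

Under $\QQ_i$ we have $B=B_{\mathsf c}$. Given $\omega_{\mathsf c}$, the reader visits the rows of $B_{\mathsf c}$ in an order in which each index is determined by the rows of $B_{\mathsf c}$ already visited. Thus, under $\QQ_i$, the conditional law of $x_i$ given $\mathcal K_i$ is
\[
\mu_i=\mu_{\mathsf c}(x_i\in\cdot\mid\M X_{B'}).
\]
This law is a function of $\mathcal F_i$, and it has an almost surely bounded density. Consequently
\begin{equation}\label{eq:indep}
\text{under $\QQ_i$, the row $x_i$ is independent of $\mathcal K_i$ given $\mathcal F_i$.}
\end{equation}
The chain rule for relative entropy along the reader's order gives
\[
\E\Bigl[\sum_{i\in B_{\mathsf c}}D(\mu_i\|\gamma)\Bigm|\omega_{\mathsf c}\Bigr]=D(\mu_{\mathsf c}\|\gamma).
\]
Every light marked row lies in exactly one set $B_{\mathsf c}$. Summing \eqref{eq:cell} over the cells, we obtain
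\begin{equation}\label{eq:budget}
\sum_{i=1}^m\int D(\mu_i\|\gamma)\,d\QQ_i\leq\frac{8k^{4k}\phi d\,\tau}\rho.
\end{equation}

\textbf{Step 3: the predictable directions.} The matrix $\E_{\QQ_i}[uu^\top+w_iw_i^\top\mid\mathcal F_i]$ is positive semidefinite and has trace $2$. Let $\M P_i$ project onto its eigenspaces with eigenvalue greater than $2/\rho$. Then $\M P_i$ has rank at most $\rho$, and it is a fixed function of $\mathcal F_i$. Put $r_i=\|\M P_iu\|^2$.

On $\Lambda_i$, an observer can read the at most $3n$ rows in $V_{\mathsf c}\cup G$. It can then list the value of $\M P_i$ for each of the at most $3^{\rho/2}\leq e^\rho$ possible pairs $B'\subset B\subset G$. Therefore, under the original measure $\PP$,
\begin{equation}\label{eq:ri}
\E[\one_{\Lambda_i}r_i]\leq q_t.
\end{equation}

\textbf{Step 4: the other directions are nearly Gaussian.} Write $\M P_i^\perp=\M I-\M P_i$, and let $\M R$ be the $2\times d$ matrix with rows $\M P_i^\perp u$ and $\M P_i^\perp w_i$. Then
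\[
\binom{h_i}{z_i}=\binom{\ip{u}{\M P_ix_i}}{\ip{w_i}{\M P_ix_i}}+\M R\M P_i^\perp x_i+\binom0{\xi_i}.
\]
If $\M P_i^\perp x_i$ were standard Gaussian on the range of $\M P_i^\perp$, the sum of the last two terms would have covariance
\[
\M\Sigma=\M R\M R^\top+\begin{pmatrix}0&0\\0&1\end{pmatrix}
=\begin{pmatrix}1-r_i&-\ip{\M P_iu}{\M P_iw_i}\\-\ip{\M P_iu}{\M P_iw_i}&2-\|\M P_iw_i\|^2\end{pmatrix}.
\]
When $r_i\leq1/4$, the quadratic form of $\M\Sigma$ at $(s_1,s_2)$ is at least $s_1^2+2s_2^2-(|s_1|/2+|s_2|)^2$. Hence $\M\Sigma\succeq\M I/4$.

Let $\M A=\M\Sigma^{-1/2}\M R$ if $r_i\leq1/4$, and $\M A=0$ otherwise. The choice of $\M P_i$ gives
\[
\bigl\|\E_{\QQ_i}[\M A^\top\M A\mid\mathcal F_i]\bigr\|\leq8/\rho.
\]
By \eqref{eq:indep}, under $\QQ_i$ and given $(\mathcal F_i,\M P_ix_i)$, the vector $\M P_i^\perp x_i$ is independent of $\mathcal K_i$, and $\M A$ has the same law as it has given $\mathcal F_i$. By the chain rule, the conditional law of $\M P_i^\perp x_i$ has relative entropy at most $D(\mu_i\|\gamma)$ on average over $\M P_ix_i$.

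Apply Lemma~\ref{lem:bl} to this conditional law, on the range of $\M P_i^\perp$. It compares the law of $(h_i,z_i)$ given $(\mathcal K_i,\M P_ix_i)$ with the Gaussian of covariance $\M\Sigma$ described above. The relative entropy between them, integrated against $\QQ_i$ over $\{r_i\leq1/4\}$, is at most
\[
\epsilon_i:=\frac8\rho\int D(\mu_i\|\gamma)\,d\QQ_i.
\]
Let $\mathcal H_i'$ be generated by $(\mathcal K_i,\M P_ix_i,z_i)$, and let $\nu_i$ be the law of $h_i$ given $\mathcal H_i'$ under $\QQ_i$. One more use of the chain rule gives
\[
\int_{\{r_i\leq1/4\}}D\bigl(\nu_i\,\|\,\N(a_i,v_i)\bigr)\,d\QQ_i\leq\epsilon_i,
\]
where $a_i$ is $\mathcal H_i'$-measurable and $v_i=\Sigma_{11}-\Sigma_{12}^2/\Sigma_{22}\in[1-2r_i,1]$.

\textbf{Step 5: conclusion.} In view of \eqref{eq:Q}, Lemma~\ref{lem:tilt} applies with $\Lambda=\Lambda_i\cap\{r_i\leq1/4\}$. On $\{r_i>1/4\}$ we use $\sigma^2\leq4\sigma^2r_i$. Together with \eqref{eq:ri}, this gives
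\[
\E\bigl[\one_{\Lambda_i}\bigl(\sigma^2-\Var(h_i\mid\mathcal H_i')\bigr)_+\bigr]\leq Cq_t+C\epsilon_i^{c_0}.
\]
On $\Lambda_i$ we have $\mathcal H_i\subset\mathcal H_i'$, so $\Var(h_i\mid\mathcal H_i)\geq\E[\Var(h_i\mid\mathcal H_i')\mid\mathcal H_i]$. By Jensen's inequality the same bound holds with $\mathcal H_i$ in place of $\mathcal H_i'$.

Finally, \eqref{eq:budget} and $\rho^2\geq d^2L^{-1/2}$ give $\sum_i\epsilon_i\leq64\,\phi d\,k^{4k+2}L^{-1/2}$. By concavity and $m\leq\phi d$, we get $\sum_i\epsilon_i^{c_0}\leq C\phi d\,\varepsilon$.
\end{proof}

\subsection{Fisher information of the transcript}

Fix a $(t,4n)$-observer, and let it also read every row that has retired by time $t$. Let $A$ be the set of all rows it reads, so that $|A|\leq5n\leq\alpha d$. Define
\[
\mathcal G=(y,\Pi_t,A,\M X_A),\qquad
\M s=(\M I-uu^\top)\,\E\Bigl[\sum_{i\notin A}h_ix_i\Bigm|\mathcal G,u\Bigr].
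\]

\begin{lemma}\label{lem:score}
We have $\E\|\M s\|^2\leq1+C\phi^2d^2\sum_{t'=0}^t(q_{t'}+\varepsilon)$.
\end{lemma}

\begin{proof}
Let $w=\M s/\|\M s\|$, or any unit vector orthogonal to $u$ if $\M s=0$. Consider the reader that first reads the rows of $A$ as the observer does, with arbitrary choices of $w_i$. It then reads the other rows in increasing order with $w_i=w$. Put
\[
\hat h_i=\E[h_i\mid\mathcal H_i],\qquad H=\E\sum_{i\notin A}\hat h_i^2,\qquad F=\E\|\M s\|^2.
\]

\textbf{Bounding $F$ by $H$.} The $\xi_i$ are centered and independent of the data, and $\one\{i\notin A\}\|\M s\|z_i$ is $\mathcal H_i$-measurable. Hence
\[
F=\E\Bigl[\|\M s\|\sum_{i\notin A}h_i\ip{x_i}{w}\Bigr]
=\E\Bigl[\|\M s\|\sum_{i\notin A}h_iz_i\Bigr]
=\E\Bigl[\|\M s\|\sum_{i\notin A}\hat h_iz_i\Bigr].
\]
Given $(u,y,\M X)$, the mean of $\sum_{i\notin A}z_i^2$ is at most $\|\M X\|^2+m$. So the Cauchy--Schwarz inequality gives
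\[
F^2\leq H\,\E\bigl[\|\M s\|^2(\|\M X\|^2+m)\bigr].
\]
Standard Gaussian bounds give $\PP(\|\M X\|^2>C\phi d)\leq e^{-\phi d}$ and $\E\|\M s\|^4\leq\E\|\M X\|^8\leq C(\phi d)^4$. By H\"older's inequality, the event $\|\M X\|^2>C\phi d$ contributes at most $C$ to $\E[\|\M s\|^2\|\M X\|^2]$. Thus $F^2\leq CH(\phi dF+1)$, which implies
\begin{equation}\label{eq:FH}
F\leq1+C\phi d\,H.
\end{equation}

\textbf{Bounding $H$.} Let $E_i$ be the event that row $i$ is active at time $t$. Let $E_{i,t'}$ be the event that it retires at time $t'\leq t$. These events partition the sample space, and $i\notin A$ implies $E_i$. Since $E_i\in\mathcal H_i$ and $\E h_i^2=\sigma^2$,
\begin{align*}
\E[\one_{E_i}\hat h_i^2]
&=\E\bigl[\one_{E_i}\bigl(\sigma^2-\Var(h_i\mid\mathcal H_i)\bigr)\bigr]+\E[\one_{E_i}(h_i^2-\sigma^2)]\\
&=\E\bigl[\one_{E_i}\bigl(\sigma^2-\Var(h_i\mid\mathcal H_i)\bigr)\bigr]+\sum_{t'\leq t}\E[\one_{E_{i,t'}}(\sigma^2-h_i^2)].
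\end{align*}
Active rows are light, so by Lemma~\ref{lem:variance} the first terms sum over $i$ to at most $C\phi d(q_t+\varepsilon)$.

For the remaining terms, take any reader at time $t'$, with $\sigma$-fields $\mathcal H_i^{(t')}$. The event $E_{i,t'}$ is determined by $\Pi_{t'}$, and on it row $i$ is light at time $t'$. Since a conditional second moment is at least the conditional variance, Lemma~\ref{lem:variance} at time $t'$ gives
\[
\sum_i\E[\one_{E_{i,t'}}(\sigma^2-h_i^2)]
\leq\sum_i\E\bigl[\one_{E_{i,t'}}\bigl(\sigma^2-\Var(h_i\mid\mathcal H_i^{(t')})\bigr)\bigr]\leq C\phi d\,(q_{t'}+\varepsilon).
\]
Therefore $H\leq C\phi d\sum_{t'\leq t}(q_{t'}+\varepsilon)$. Substituting this in \eqref{eq:FH} proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Keep the observer of the previous subsection. Whether $A$ equals a given set is determined by $y$, $\Pi_t$ and the rows in that set. So, by Bayes' formula, the density of $u$ given $\mathcal G$ is proportional to $e^{\beta\|\M X_Au\|^2/2}\psi(u)$, where
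\[
\psi(u)=e^{\sqrt{\eta d}\,\ip{y}{u}}\int\one\{\Pi_t(y,\M X_A,\M X_{[m]\setminus A})=\pi\}\prod_{i\notin A}\sigma^{-1}e^{\beta\ip{x_i}{u}^2/2}\gamma(dx_i)
\]
and $\pi$ is the observed transcript. Almost surely $\psi$ is positive. It is smooth because $\beta<1$, and differentiating under the integral gives
\[
\nabla\log\psi=\sqrt{\eta d}\,(\M I-uu^\top)y+\beta\M s.
\]
Since $\E\|y\|^2\leq2d$, we have $\E\|\nabla\log\psi\|^2\leq4\eta d^2+2\E\|\M s\|^2$.

By Lemma~\ref{lem:norm}, the matrix $\M B=\beta\M X_A^\top\M X_A$ satisfies the hypothesis of Lemma~\ref{lem:sphere}, except on a $\mathcal G$-measurable event of probability at most $e^{-cd}$. The observer's list is a function of $\mathcal G$. Applying Lemma~\ref{lem:sphere} given $\mathcal G$, we find
\begin{equation}\label{eq:obs}
\E\max_{\M P\in\mathcal L}\|\M Pu\|^2\leq e^{-cd}+\frac{C\rho}d+C\eta+\frac C{d^2}\E\|\M s\|^2\leq C(\eta+\varepsilon)+\frac C{d^2}\E\|\M s\|^2.
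\end{equation}
The last step uses $e^{-cd}\leq C\rho/d$ and $\rho/d\leq2L^{-1/4}\leq2\varepsilon$.

For $t=0$ the transcript is empty. The integral in $\psi$ then equals one and $\M s=0$, so $q_0\leq C(\eta+\varepsilon)$. For $0\leq t<k$, we combine \eqref{eq:step}, \eqref{eq:obs} and Lemma~\ref{lem:score} to get
\[
q_{t+1}\leq q_t(4n)\leq C(\eta+\varepsilon)+C\phi^2\sum_{t'=0}^t(q_{t'}+\varepsilon).
\]
By induction, $q_t\leq(C\phi^2)^{t+1}(\eta+\varepsilon)$ for a larger $C$. Since $k\leq CK$ and $K,\phi\geq2$, we have $(C\phi^2)^{k+1}\leq\phi^{C'K}$ and $\varepsilon\leq K^{C'K}L^{-c_0/2}$, with $C'$ depending only on $\theta$. The second inequality in \eqref{eq:step} completes the proof.\qed

\subsection{Proof of Corollaries~\ref{co:cold} and~\ref{co:warm}}

Let $c,C$ be the constants of Theorem~\ref{thm:main}, and take $\tilde{\M P}=\tilde u\tilde u^\top$.

In Corollary~\ref{co:cold}(a), $K=O(1+c_1\log L/\log\log L)$. So $(\phi K)^{CK}\leq L^{c/2}$ if $c_1$ is small and $L$ is large, and the claim follows.

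For Corollary~\ref{co:cold}(b), recall that the rows are independent and identically distributed given $u$. We may therefore answer the $j$th distinct index requested with row $j$ of a matrix that has $\min\{m,T\}$ rows. Storing the requested indices takes $O(T\log(m+d))$ more bits. As $T\leq d\log L$, this divides $L$ by $O(\log L)$. Now apply Theorem~\ref{thm:main} with $\phi=2+T/d\leq2+\log L$. We have $K\log(\phi K)=O\bigl(c_1\log L+(\log\log L)^2\bigr)$, and we conclude as before.

In Corollary~\ref{co:warm}, $K=O(1+c_1\log(1/\eta))$. So $\phi^{CK}\eta\leq C_1\eta^{1/2}$ for small $c_1$. Since $\log(1/\eta)\leq\log L/\log\log L$, the second term of \eqref{eq:main} is bounded as in Corollary~\ref{co:cold}(a).\qed

\section{Proofs for Section~\ref{sec:app}}\label{sec:pfapp}

\subsection{Proof of Theorem~\ref{thm:rsvd}}

By \eqref{eq:bbp}, there is a constant $\zeta<1$ such that $\hat\lambda_2/\hat\lambda_1\leq\zeta$ and $1\leq\hat\lambda_1=O(1)$ with probability tending to one. In $O(\log d)$ multiplications by $\hat{\M M}$, the iterates and the rounding errors grow by at most a power of $d$. It therefore suffices to store each number with $O(\log d)$ bits.

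For (a), the memory accommodates $\sk\asymp d^{1-\delta}/\log d$ columns. For rank one and $\sk\geq C\log d$, Theorem~1 of \cite{ZT} states that
\[
d_2(\hat u_g,\hat u)\leq C(d/\sk)^{1/2}(\hat\lambda_2/\hat\lambda_1)^g
\]
with probability tending to one. The right side tends to zero for $g=\lceil\delta\log d/\log(1/\zeta)\rceil$.

For (b), we have $L\sim d^\delta$, so the first claim is Corollary~\ref{co:cold}(a). Suppose that the second claim fails. Then for some $\epsilon>0$, along a subsequence, $|\ip{\tilde u}{\hat u}|\geq\epsilon$ with probability at least $\epsilon$. Append a constant number of power iterations, depending on $\epsilon$, started at $\tilde u$. This costs $O(m)$ reads and $O(d\log d)$ bits. By \eqref{eq:bbp}, the result has correlation with $u$ bounded away from zero with probability at least $\epsilon/2$. If $c_2$ is small enough, this contradicts Corollary~\ref{co:cold}(a).\qed

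\medskip
The same facts give the upper bound stated after Corollary~\ref{co:warm}. Given $(u,\M X)$, the variable $\ip{y}{\hat u}$ is normal with mean $\sqrt{\eta d}\,\ip{u}{\hat u}$ and variance one. In the range considered, $\eta d\to\infty$ because $L\leq d$. Also $\|y\|^2=O_{\PP}(d)$. So the tangent of the angle between $\hat{\M M}^gy$ and $\hat u$ is $O_{\PP}(\eta^{-1/2}\zeta^g)$, and $g=O(\log(1/\eta))$ passes suffice.

\subsection{Proof of Corollary~\ref{co:missing}}

The pattern of missing entries is independent of the data and can be drawn from the seed. So we may assume that $p=1$.

Fix $j$ and condition on the columns of $\M U$ other than $u_j$. Let $\mathcal W$ be their orthogonal complement. Then $u_j$ is uniform on the unit sphere of $\mathcal W$. The projections of the rows on $\mathcal W$ follow \eqref{eq:model} in dimension $d-k_0+1$, with spike $\theta_j$. The remaining components of the rows are independent of these projections and of $u_j$, so they too can be drawn from the seed.

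Let $\tilde{\M P}$ project onto the image of the column space of $\tilde{\M U}$ under the orthogonal projection to $\mathcal W$. It has rank at most $k_0$, and $\|\tilde{\M U}^\top u_j\|\leq\|\tilde{\M P}u_j\|$. As in Corollary~\ref{co:cold}(a), Theorem~\ref{thm:main} gives $\E\|\tilde{\M U}^\top u_j\|^2\to0$. Hence $\tilde{\M U}^\top\M U\to0$ in probability.

It follows that, uniformly over orthogonal $\M W$,
\[
(\tilde{\M U}-\M U\M W)^\top(\tilde{\M U}-\M U\M W)=2\M I+o_{\PP}(1).
\]
Taking the norm gives the first claim. Taking the trace gives the second, since the largest squared row norm is at least the average one.\qed

\begin{thebibliography}{99}\small
\bibitem{Ajtai} M.~Ajtai. A non-linear time lower bound for Boolean branching programs. \emph{Theory of Computing} 1, 2005.
\bibitem{BS} J.~Baik and J.~W.~Silverstein. Eigenvalues of large sample covariance matrices of spiked population models. \emph{J.\ Multivariate Anal.} 97, 2006.
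\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BJS} P.~Beame, T.~S.~Jayram and M.~Saks. Time--space tradeoffs for branching programs. \emph{J.\ Comput.\ System Sci.} 63, 2001.
\bibitem{BSSV} P.~Beame, M.~Saks, X.~Sun and E.~Vee. Time--space trade-off lower bounds for randomized computation of decision problems. \emph{J.\ ACM} 50, 2003.
\bibitem{BGJ} G.~Ben Arous, R.~Gheissari and A.~Jagannath. Online stochastic gradient descent on non-convex losses from high-dimensional inference. \emph{J.\ Mach.\ Learn.\ Res.} 22, 2021.
\bibitem{BN} F.~Benaych-Georges and R.~R.~Nadakuditi. The singular values and vectors of low rank perturbations of large rectangular random matrices. \emph{J.\ Multivariate Anal.} 111, 2012.
\bibitem{BRS} A.~Borodin, A.~Razborov and R.~Smolensky. On lower bounds for read-$k$-times branching programs. \emph{Comput.\ Complexity} 3, 1993.
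\bibitem{CLCPC} C.~Cai, G.~Li, Y.~Chi, H.~V.~Poor and Y.~Chen. Subspace estimation from unbalanced and incomplete data matrices: $\ell_{2,\infty}$ statistical guarantees. \emph{Ann.\ Statist.} 49, 2021.
\bibitem{CC} E.~Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom.\ Funct.\ Anal.} 19, 2009.
\bibitem{Dey} A.~Dey. The phase transition in online PCA depends on $n/d\log(d)$, not $n/d$. arXiv:2607.23914, 2026.
\bibitem{DH} R.~Dudeja and D.~Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann.\ Statist.} 52, 2024.
\bibitem{GHPS} S.~Garg, J.~Hastings, C.~Pabbaraju and V.~Sharan. A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770, 2026.
\bibitem{HMT} N.~Halko, P.-G.~Martinsson and J.~A.~Tropp. Finding structure with randomness. \emph{SIAM Review} 53, 2011.
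\bibitem{KW} P.~Kacham and D.~P.~Woodruff. Lower bounds on adaptive sensing for matrix recovery. arXiv:2311.17281, 2023.
\bibitem{LTWY} X.~Lyu, A.~Tal, H.~Wu and J.~Yang. Tight time-space lower bounds for constant-pass learning. arXiv:2310.08070, 2023.
\bibitem{MM} C.~Musco and C.~Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. \emph{NeurIPS}, 2015.
\bibitem{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J.\ Funct.\ Anal.} 173, 2000.
\bibitem{Paul} D.~Paul. Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist.\ Sinica} 17, 2007.
\bibitem{PGVSV} A.~Pensia, D.~Gupta, K.~A.~Verchand, V.~Sharan and A.~Vedantam. Memory-sample tradeoffs in high-dimensional statistics. arXiv:2612.42591, 2026.
\bibitem{PX} E.~Price and Z.~Xun. Spectral guarantees for adversarial streaming PCA. arXiv:2408.10332, 2024.
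\bibitem{Raz} R.~Raz. Fast learning requires good memory: a time-space lower bound for parity learning. \emph{FOCS}, 2016.
\bibitem{Shamir} O.~Shamir. A stochastic PCA and SVD algorithm with an exponential convergence rate. \emph{ICML}, 2015.
\bibitem{SSV} V.~Sharan, A.~Sidford and G.~Valiant. Memory-sample tradeoffs for linear regression with small error. arXiv:1904.08544, 2019.
\bibitem{SER17} M.~Simchowitz, A.~El Alaoui and B.~Recht. On the gap between strict-saddles and true convexity: an $\Omega(\log d)$ lower bound for eigenvector approximation. arXiv:1704.04548, 2017.
\bibitem{SER18} M.~Simchowitz, A.~El Alaoui and B.~Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. arXiv:1804.01221, 2018.
\bibitem{Ver} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{ZT} Y.~Zhang and M.~Tang. Perturbation analysis of randomized SVD and its applications to statistics. arXiv:2203.10262, 2022.
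\end{thebibliography}
\end{document}
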